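\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\op}[1]{\mathcal{#1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cur}{\mathsf{j}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\ang}{\nabla^{\mathrm{tan}}}
\newcommand{\Lb}{\underline{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
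\DeclareMathOperator{\grad}{grad}

\begin{document}
\title{Small data global existence and decay for\\
Yang--Mills--Higgs--Dirac systems near an arbitrary\\
vacuum in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}\
We prove that every local minimum of the Higgs potential is an asymptotically
stable state of the Yang--Mills--Higgs--Dirac system on $\R^{1+3}$, for small
smooth perturbations which coincide with a Coulomb field outside a ball. The
compact gauge group, the representations, the Yukawa couplings and the pattern
of symmetry breaking are arbitrary, and massive and massless charged fields may
coexist. In particular, the vacuum of the classical Standard Model is stable.\\

\noindent{\bf Key Words:}\
Yang--Mills--Higgs--Dirac system; Standard Model; wave--Klein--Gordon systems;
long-range interaction.\\

\noindent{\bf 2020 Mathematics Subject Classification:}\
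35L71, 35B40, 70S15

\section{Introduction}\label{sec_intro}

We study the large time behavior of classical gauge theories on Minkowski space
$\R^{1+3}$, with signature $(-,+,+,+)$. The equations are
\begin{equation}\label{YMHD}
\left\{\begin{array}{l}
\jb{\op D^\mu\op F_{\mu\lambda},X}
=\jb{\op D_\lambda\Phi,X\Phi}+\jb{i\alpha_\lambda\chi,X\chi}
\qquad (X\in\fg),\\[1mm]
\op D^\mu\op D_\mu\Phi
=\grad_\Phi\bigl(U(\Phi)+\jb{\op Y(\Phi)\chi,\chi}\bigr),\\[1mm]
i\alpha^\mu\op D_\mu\chi=\op Y(\Phi)\chi .
\end{array}\right.
\end{equation}
Here $G$ is a compact Lie group whose Lie algebra $\fg$ carries an invariant
inner product, and $\op D=\pa+\op A$ is a connection with curvature $\op F$.
The Higgs field $\Phi$ takes values in an orthogonal representation $\R^n$ of
$G$, and $U$ is smooth and invariant. The fermion field $\chi$ takes values in
$(\C^2\otimes\Sigma_L)\oplus(\C^2\otimes\Sigma_R)$, where $\Sigma_L$,
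$\Sigma_R$ are unitary representations of $G$. With the Pauli matrices
$\mathsf s_j$ and a smooth equivariant map
$Y:\R^n\to\mathrm{Hom}(\Sigma_R,\Sigma_L)$, we have set
\[
\alpha^0=1,\qquad
\alpha^j=\begin{pmatrix}-\mathsf s_j&0\\0&\mathsf s_j\end{pmatrix},\qquad
\op Y=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}.
\]
On complex spaces, $\jb{\cdot,\cdot}$ is the real part of the Hermitian
product. The system \eqref{YMHD} comes from the Lorentz invariant Lagrangian
\[
-\tfrac14\jb{\op F_{\mu\lambda},\op F^{\mu\lambda}}
-\tfrac12\jb{\op D_\mu\Phi,\op D^\mu\Phi}-U(\Phi)
+\jb{i\alpha^\mu\op D_\mu\chi-\op Y(\Phi)\chi,\chi}.
\]
A local minimum $\Phi_0$ of $U$ gives the stationary solution
$(\op A,\Phi,\chi)=(0,\Phi_0,0)$, called a {\em vacuum}. The problem is whether
small perturbations of a vacuum exist globally and decay. Since the energy of
the fermions has no sign, even global existence is at issue.

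We review what is known. Without fermions, and for non-negative quartic
potentials, Eardley--Moncrief \cite{EM} proved global existence for large
data; their argument gives no decay. If all fields are massless and the theory
is conformally invariant, Choquet-Bruhat--Christodoulou \cite{CC} obtained
small global solutions by conformal compactification. See \cite{WYY} for more
recent decay results for Yang--Mills--Higgs fields. Masses destroy the
conformal invariance and create a long-range interaction: a massive field of
size $t^{-3/2}$ generates potentials of size $t^{-1}$, which act back on it.
This has been analyzed for abelian gauge groups, namely for the massive
Maxwell--Klein--Gordon system (\cite{Ps}, \cite{KWY}, \cite{FWY}) and the
Maxwell--Dirac system (\cite{FST}, \cite{HIS}). Models with a neutral massless
scalar are treated in \cite{LM}, \cite{IP}, \cite{Bo}.

For spontaneously broken symmetry, the closest results are due to Tsutsumi
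\cite{Ts1}, \cite{Ts2} and Dong--LeFloch--Wyatt \cite{DLW}. They concern a
completely broken $U(1)$ symmetry, so that no massless gauge field is left.
In \cite{DLW} this model is presented as a step towards the non-abelian
Glashow--Weinberg--Salam theory. We have not found a published solution of the
stability problem for that theory, or for the full Standard Model. In the
latter, massive charged particles interact with massless neutrinos and with a
massless gauge field which is itself non-abelian.

Our purpose is to prove stability for all systems \eqref{YMHD} and all their
vacua at once. The guiding idea is taken from the work of Sakoda--Sunagawa
\cite{SS} on quadratic Schr\"odinger systems in $\R^2$. There the reduced
equation for the profile is not solved. A positive Hermitian form conserved by
it gives the sharp decay, while the derivatives of the profile, for which this
structure is lost, are allowed to grow slowly.

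\section{Main Results}\label{sec_result}

We fix some notation. Let $\Phi_0$ be a critical point of $U$ with
$U''(\Phi_0)\ge0$. Let $H\subset G$ be its stabilizer, and write
$\fg=\fh\oplus\fp$ with $\fp=\fh^\perp$. Superscripts $\fh$, $\fp$ denote the
corresponding components. The Hessian vanishes on $\fp\Phi_0$ and preserves
$\op N=(\fp\Phi_0)^\perp$. We split $\op N=\op N_0\oplus\op N_1$ orthogonally,
with $\op N_0=\op N\cap\ker U''(\Phi_0)$. A positive $H$-equivariant mass
operator $M$ is defined on $\op N_1$ and on $\fp$ by
\[
M^2=U''(\Phi_0)\ \text{ on }\op N_1,\qquad
\jb{M^2X,X'}=\jb{X\Phi_0,X'\Phi_0}\quad(X,X'\in\fp).
\]
Suppose that $\Phi$ stays close to the orbit $G\Phi_0$ on a contractible
domain. By the tubular neighborhood theorem, a smooth gauge transformation
brings the fields into the {\em unitary gauge}
\begin{equation}\label{unitary}
\Phi=\Phi_0+\sigma_0+\sigma_1,\qquad \op A=A+W,\qquad \chi=\chi_0+\chi_1 .
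\end{equation}
Here $\sigma_k\in\op N_k$ is small, $A$ is $\fh$-valued, $W$ is $\fp$-valued,
$\chi_0\in\ker\op Y(\Phi_0)$ and $\chi_1\perp\ker\op Y(\Phi_0)$. This gauge is
unique up to $H$-valued transformations, which leave all norms below
unchanged. We put $D=\pa+A$. The fields $\sigma_1,W,\chi_1$ are massive, and
$\sigma_0,A,\chi_0$ are massless.

We pose the Cauchy problem at $t=2$ in the temporal gauge $\op A_0=0$, and
write $r=|x|$. Smooth data $(\op A_j,\op F_{j0},\Phi,\pa_t\Phi,\chi)$ are
called {\em admissible} if they satisfy the Gauss law, which is the case
$\lambda=0$ of the first equation in \eqref{YMHD}, and if for $r\ge1$ they
equal $(0,Qx_j/r^3,\Phi_0,0,0)$ with some $Q\in\fh$.

\begin{thm}\label{thm_main}
Assume that
\begin{description}
\item[{\rm({\bf a})}] $U'(\Phi_0)=0$ and $U''(\Phi_0)\ge0$;
\item[{\rm({\bf b})}] $U'''(\Phi_0)(f,f,f)=0$ for all
$f\in\ker U''(\Phi_0)$.
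\end{description}
For every $\delta>0$ there are an integer $N$ and constants $\eps_0,C>0$ with
the following property. If the data are admissible and
\[
\eps:=\bigl\|(\op A_j,\op F_{j0},\Phi-\Phi_0,\pa_t\Phi,\chi)|_{t=2}
\bigr\|_{H^{N+4}(\R^3)}\le\eps_0,
\]
then \eqref{YMHD} has a unique smooth solution on $[2,\infty)\times\R^3$ with
$\op A_0=0$. It can be put globally in the unitary gauge, and
\begin{align}
|\sigma_1|+|D\sigma_1|+|W|+|\op F^\fp|+|\chi_1|&\le C\eps\,t^{-3/2},
\label{dec1}\\
|\sigma_0|+\jb{t-r}^{1/2}|\chi_0|
+\jb{t-r}\bigl(|D\sigma_0|+|\op F^\fh|\bigr)&\le C\eps\,t^{-1+\delta},
\label{dec2}
\end{align}
where $\jb{t-r}=1+|t-r|$ and the norms are those of Cartesian components.
\end{thm}

The asymptotic behavior of the massive fields is given in
Corollary~\ref{cor_scat} below.

\begin{rmk}
Every local minimum of $U$ satisfies ({\bf a}) and ({\bf b}), because a
non-negative cubic form is zero. Condition ({\bf b}) cannot be dropped:
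$U=-\Phi^3/3$ gives $\pa_t^2\Phi-\Delta\Phi=\Phi^2$, for which small solutions
blow up \cite{Jo}. No relation among the masses is required or excluded.
\end{rmk}

\begin{rmk}
The Standard Model, with commuting spinors as in \cite{DLW}, corresponds to
$G=SU(3)\times SU(2)\times U(1)$, $\Phi\in\C^2$,
$U=c_1(|\Phi|^2-c_2)^2$ with $c_1,c_2>0$, and a real linear map $Y$. Then
$\fh=\mathfrak{su}(3)\oplus\mathfrak u(1)$. The theorem applies for all values
of the Yukawa couplings, so neutrinos, or any other fermions, may be massless.
It also covers the electroweak theory alone, grand unified models of the form
\eqref{YMHD}, and potentials with flat directions, including $U=0$.
\end{rmk}

\begin{rmk}
Admissible data are plentiful. If $\op A_j=0$ at $t=2$, the Gauss law
prescribes the ordinary divergence of $\op F_{j0}$. It has an admissible
solution whenever the matter data are supported in $r<1$ and their total charge
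lies in $\fh$.
\end{rmk}

\begin{rmk}
We point out two limitations. First, several of the abelian results quoted above
allow data with non-compact tails, and we do not treat these. Second,
\eqref{dec2} loses $t^\delta$. Our proof does give
$|\sigma_0|\le C\eps/t$ for $r\le t/2$, and
$\|\op F^\fh(t,r\,\cdot)\|_{L^2(\mathbb S^2)}\le C\eps\,t^{-1}\jb{t-r}^{-1}$
for $r\ge t/2$, without loss.
\end{rmk}

We explain the mechanism heuristically. Put $\rho=\sqrt{t^2-r^2}=e^\tau$, so
that the interior of the light cone is conformal to $\R_\tau\times\HH$. The
profile $\Psi$ of the massive fields obeys, to leading order,
\begin{equation}\label{reduced}
D_\tau\Psi=\bigl(\rho\Lambda+\op H(\phi)\bigr)\Psi,\qquad
\phi\approx\rho\sigma_0 .
\end{equation}
The skew-symmetric matrix $\Lambda$ contains the masses. The connection in
$D_\tau$ and the matrix $\op H(\phi)$ are the long-range terms. They need not
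converge as $\tau\to\infty$, and their values at different times need not
commute. However, the Lagrangian structure makes them skew-symmetric, so
$|\Psi|$ is conserved. This is the counterpart of the structural condition in
\cite{SS}. As in that paper, we can only expect $\nabla\Psi=O(\rho^\delta)$.

The new difficulty is that \eqref{reduced} is not closed. The fields $A$ and
$\phi$ solve nonlinear Yang--Mills and wave equations on $\R\times\HH$, with
sources which are quadratic in $\Psi$ and do not decay in $\tau$. To obtain slow
growth of derivatives we need the curvature to be small in $L^3$, locally in
space and {\em uniformly} in $\tau$. We must therefore gain regularity without
differentiating the charge density in space. We do this by commuting the
Yang--Mills equations with the covariant curl, which removes the charge
density, and the wave equation with $D_\tau$, under which the resonant sources
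remain bounded. The commuted fields are estimated by a damped weighted energy
inequality. A similar inequality shows that massless fermions leave every
compact subset of $\HH$ exponentially fast in $\tau$, although the gauge field
does not decay.

Several tools are borrowed. Hyperboloids and the reduction to an ODE along rays
go back to \cite{Kl}, \cite{DFX}, and normal forms to \cite{Sh}; see also
\cite{Ts2}, \cite{Ka}. The weighted inequalities are versions on $\HH$ of the
$r^p$-method of Dafermos--Rodnianski \cite{DR}. For fermions we apply it to
Teukolsky's decoupled equation \cite{Te}, as was done for the free Dirac field
on a black hole background in \cite{MZ}.

\section{Preliminaries}\label{sec_prelim}

In this section we rewrite the equations and collect the linear estimates. We
write $f\lesssim g$ for $f\le Cg$, where $C$ is independent of $\eps$, of time
and of the solution. The symbol $f*g$ stands for an equivariant bilinear
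expression with constant coefficients, and $1*f$ for a linear one.

\subsection{The equations in the unitary gauge}

We assign to each field a {\em weight}, which is its expected decay rate in
$\rho$:
\[
\sigma_0:\ 1;\qquad
\sigma_1,\ D\sigma_1,\ W,\ \op F^\fp,\ \chi_0,\ \chi_1:\ \tfrac32;\qquad
D\sigma_0,\ \op F^\fh:\ 2 .
\]
The weight of a monomial is the sum of the weights of its factors. We write
$O_w$ for a smooth function of these fields, defined near $0$ and equivariant
under $H$ and the Lorentz group, whose Taylor monomials all have weight at
least $w$. We define $\cur(f,f')\in\fh$ by $\jb{\cur(f,f'),X}=\jb{f',Xf}$ for
$X\in\fh$. Note that $\cur(f,f)=0$. If $F$ is the curvature of $A$, then
\begin{equation}\label{curv}
\op F^\fh_{\mu\lambda}=F_{\mu\lambda}+[W_\mu,W_\lambda]^\fh,\qquad
\op F^\fp_{\mu\lambda}=D_\mu W_\lambda-D_\lambda W_\mu+[W_\mu,W_\lambda]^\fp .
\end{equation}

\begin{lem}\label{lem_struct}
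There is an $H$-equivariant quadratic change of variable
$\sigma=\sigma_0+\sigma_1\mapsto\sigma'$, which changes each of
$\sigma_k,D\sigma_k$ by terms whose weight is larger by at least $1/2$, such
that
\begin{align}
D^\mu W_\mu&=O_{5/2},\label{s1}\\
D^\mu D_\mu\sigma_1'&=M^2\sigma_1'+S(\sigma_0)\sigma_1'+O_3,\qquad
D^\mu D_\mu\sigma_0'=O_3,\label{s2}\\
D^\mu\op F^\fp_{\mu\lambda}
&=M^2W_\lambda+S(\sigma_0)W_\lambda+\sigma_0*D_\lambda\sigma_1+O_3,\label{s3}\\
D^\mu\op F^\fh_{\mu\lambda}
&=\cur(\sigma_0,D_\lambda\sigma_0)+\cur(\sigma_1,D_\lambda\sigma_1)
+\cur(\chi,i\alpha_\lambda\chi)-[W^\mu,\op F^\fp_{\mu\lambda}]^\fh+O_{7/2},
\label{s4}\\
i\alpha^\mu D_\mu\chi&=\bigl(\op Y(\Phi_0)+\op Y'(\Phi_0)\sigma_0\bigr)\chi+O_3 .
\label{s5}
\end{align}
Here $S(\sigma_0)$ is linear in $\sigma_0$ and symmetric on $\op N_1$ and on
$\fp$.
\end{lem}

\begin{proof}
We have
\[
\op D^\mu\op D_\mu\Phi=D^\mu D_\mu\sigma+2W^\mu D_\mu\sigma
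+(D^\mu W_\mu)\Phi+W^\mu W_\mu\Phi .
\]
Pair the Higgs equation with $X\Phi_0$, $X\in\fp$. The term
$D^\mu D_\mu\sigma\in\op N$ drops out. By the invariance of $U$,
$\jb{\grad U(\Phi),X\Phi_0}=-\jb{\grad U(\Phi),X\sigma}$, which has weight at
least $5/2$. Hence $(M^2+1*\sigma)D^\mu W_\mu=O_{5/2}$, and \eqref{s1} follows.

The $\op N$-component of the Higgs equation now reads
\[
D^\mu D_\mu\sigma=M^2\sigma_1+c(\sigma_0,\sigma_0)+2c(\sigma_0,\sigma_1)+O_3,
\]
where $\jb{c(f,f'),f''}=\frac12U'''(\Phi_0)(f,f',f'')$ on $\op N$. By
({\bf b}), $c(\sigma_0,\sigma_0)\in\op N_1$. Let $\Pi_k$ be the projection onto
$\op N_k$, and put
\[
\sigma_1'=\sigma_1+M^{-2}c(\sigma_0,\sigma_0),\qquad
\sigma_0'=\sigma_0-2\Pi_0c(\sigma_0,M^{-2}\sigma_1).
\]
The assertion on the weights is clear, and it passes to the inverse map.
Since $D^\mu D_\mu\sigma_0=O_{5/2}$ and
$D^\mu D_\mu\sigma_1=M^2\sigma_1+O_2$, the Leibniz rule gives \eqref{s2} with
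$S(\sigma_0)=2\Pi_1c(\sigma_0,\cdot)$.

Next,
$\op D^\mu\op F_{\mu\lambda}=D^\mu\op F_{\mu\lambda}+[W^\mu,\op F_{\mu\lambda}]$
with $[\fh,\fp]\subset\fp$, and
\[
\jb{\op D_\lambda\Phi,X\Phi}=\jb{D_\lambda\sigma,X\sigma}+\jb{W_\lambda\Phi,X\Phi}.
\]
For $X\in\fp$ this gives \eqref{s3}, with
$\jb{S(\sigma_0)W,X}=\jb{W\Phi_0,X\sigma_0}+\jb{W\sigma_0,X\Phi_0}$. For
$X\in\fh$ we have $X\Phi=X\sigma$ and $X\op N_k\subset\op N_k$, which gives
\eqref{s4}. Finally, \eqref{s5} is the Taylor expansion of the Dirac equation.
\end{proof}

\subsection{The equations on $\R\times\HH$}

We write points inside the light cone as $\rho y$, with $\rho=e^\tau$ and
$y=(\cosh R,\omega\sinh R)\in\HH$, $\omega\in\mathbb S^2$. We put
\[
s=\sinh R,\qquad \tau_0=\log2,
\]
and note that $t-r=\rho e^{-R}$. Components now refer to an orthonormal
Minkowski frame $e_0=\pa_\rho$, $e_a$ ($a=1,2,3$), unless they are called
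Cartesian. Tensors and spinors thereby become sections of Euclidean bundles
over $\HH$. We denote by $\nabla$ the metric connection on these bundles given
by $A$ and the Levi-Civita connection of $\HH$. The operators $\dv$, $\curl$
and $\Delta$ are formed with $\nabla$. Equivariant multilinear maps are
parallel, and equivariant nonlinear maps obey the chain rule.

The rescaled curvature of $A$ is $E_a=\rho^2F_{a0}$,
$B_a=\frac12\rho^2\epsilon_{abc}F_{bc}$. Thus $[\nabla_a,D_\tau]=E_a$, and
$[\nabla_a,\nabla_b]$ is $\epsilon_{abc}B_c$ plus the constant curvature of
$\HH$. The Bianchi identity reads
\begin{equation}\label{bianchi}
D_\tau B=-\curl E,\qquad \dv B=0 .
\end{equation}
We put $\op Z=E+iB$, and we define $\op E,\op B$ from $\op F^\fh$ in the same
way as $E,B$ from $F$. The other unknowns are
\begin{gather*}
(h,p,d_a)=\rho^{3/2}(M\sigma_1',D_0\sigma_1',D_a\sigma_1'),\\
(w_a,\mathsf e_a,w_0,\mathsf b_a)=\rho^{3/2}
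\bigl(MW_a,\op F^\fp_{a0},MW_0,\tfrac12\epsilon_{abc}\op F^\fp_{bc}\bigr),\\
\phi=\rho\sigma_0',\qquad \pi=D_\tau\phi,\qquad \nu=\rho^{3/2}\chi_0 .
\end{gather*}
We group them as follows:
\begin{gather*}
\psi=(h,p,w,\mathsf e,\rho^{3/2}\chi_1),\qquad
\psi^\flat=(d,w_0,\mathsf b),\\
u=(\psi,\psi^\flat),\qquad v=(\op E,\op B,\phi,\nabla\phi,\pi),\qquad
V=(u,v,\nu).
\end{gather*}
By \eqref{curv},
\begin{equation}\label{EE}
(E,B)=(\op E,\op B)+\rho^{-1}u*u .
\end{equation}
The letter $\op R$ denotes any equivariant expression which is $\rho^{-1/2}$
times a finite sum of monomials of degree $2$, $3$ or $4$ in $V$. The
coefficients may be non-positive powers of $\rho$ times smooth functions of the
unscaled fields.

\begin{lem}\label{lem_sys}
There are parallel endomorphisms $\Lambda$ (skew-symmetric), $\Gamma^a$
(symmetric) and $\beta$ such that
\begin{equation}\label{sys}
\left\{\begin{array}{l}
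D_\tau u=\rho\Lambda u+\Gamma^a\nabla_au+\beta u+\phi*(u,\nu)+\op R,\\
D_\tau v=\Gamma^a\nabla_av+\beta v+\phi*v+\phi*\phi*\phi+(u,\nu)*(u,\nu)+\op R,\\
D_\tau\nu=-\alpha^a\nabla_a\nu+\phi*(\psi,\nu)+\op R .
\end{array}\right.
\end{equation}
More precisely, the following hold.
\begin{itemize}
\item[(1)] $\Lambda$ acts invertibly on $\psi$, and
\begin{gather}
D_\tau\psi=\rho\Lambda\psi+\ell(\psi,\nabla\psi)+\Xi(\phi)\psi
+1*\nabla\psi^\flat+\phi*(\psi^\flat,\nu)
+\rho^{-1/2}\bigl(\op P(V)+\op R\bigr),\label{psi}\\
\psi^\flat=\rho^{-1}(1*\nabla\psi)+\rho^{-1/2}\op R.\label{flat}
\end{gather}
The map $\ell$ is linear and anticommutes with $\Lambda$, and the polynomial
$\op P$ comes from monomials of weight $3$. The matrix $\Xi(\phi)$ is linear in
$\phi$, and the mean value $\op H(\phi)$ of
$e^{-\vartheta\Lambda}\Xi(\phi)e^{\vartheta\Lambda}$ over $\vartheta\in\R$ is
skew-symmetric.
\item[(2)] We have
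\begin{equation}\label{max}
\begin{aligned}
D_\tau\op E-\curl\op B
&=\cur(\phi,\nabla\phi)+\op Q(\psi)+\psi*\psi^\flat+\nu*\nu+\op R,\\
\dv\op E&=\cur(\phi,\pi)+u*u+\nu*\nu+\op R,
\end{aligned}
\end{equation}
where $\op Q$ is quadratic and $\op Q(e^{\vartheta\Lambda}\psi)$ has mean value
zero in $\vartheta$.
\item[(3)] We have
\begin{equation}\label{wave}
D_\tau\pi=(\Delta+1)\phi+\phi*\phi*\phi+(u,\nu)*(u,\nu)+\op R .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
In the first order equation for a field of weight $k$, a monomial of weight
$k'$ acquires the factor $\rho^{1+k-k'}$ after rescaling. By Taylor's theorem,
$O_3$ becomes $\op R$ if $k=3/2$, and $O_{7/2}$ becomes $\op R$ if $k=2$. In the
first case, separating the monomials of weight exactly $3$ gives
$\rho^{-1/2}(\op P+\op R)$.

For scalars,
$D^\mu D_\mu=\rho^{-2}(-D_\tau^2-2D_\tau+\Delta)$. For one-forms,
$D^\mu W_\mu=\rho^{-1}(-D_\tau W_0-3W_0+\nabla^aW_a)$. The Maxwell and Dirac
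operators are conformally covariant. Therefore \eqref{curv},
\eqref{s1}--\eqref{s3} and the Bianchi identity for $\op F$ give, modulo
$\op R$,
\begin{align*}
D_\tau h&=\rho Mp+\tfrac32h,&
D_\tau p&=-\rho Mh-\tfrac32p+\dv d-S(\phi)M^{-1}h,\\
D_\tau w&=-\rho M\mathsf e+\tfrac12w+\nabla w_0,&
D_\tau\mathsf e&=\rho Mw-\tfrac12\mathsf e+\curl\mathsf b+S(\phi)M^{-1}w+\phi*d,\\
D_\tau d&=\nabla p+\tfrac12d,&
D_\tau w_0&=\dv w-\tfrac32w_0+\phi*(u,\nu),\\
D_\tau\mathsf b&=-\curl\mathsf e-\tfrac12\mathsf b .
\end{align*}
The remaining components of these equations say that
$M(d,w_0,\mathsf b)=\rho^{-1}(\nabla h,\dv\mathsf e,\curl w)$ modulo
$\rho^{-1/2}\op R$, which is \eqref{flat}. For $\tilde\chi=\rho^{3/2}\chi$,
\eqref{s5} becomes
\[
D_\tau\tilde\chi+\alpha^a\nabla_a\tilde\chi
=-i\rho\op Y(\Phi_0)\tilde\chi-i(\op Y'(\Phi_0)\phi)\tilde\chi+\op R .
\]
The matrices $\alpha^a$ anticommute with $\op Y(\Phi_0)$, so they preserve its
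kernel and its range. Also, $\mathrm{diag}(1,-1)$ anticommutes with $\Lambda$
on $(h,p)$ and on $(w,\mathsf e)$. This proves \eqref{psi}.

On the fermions, $\Xi(\phi)$ is skew-symmetric. On $(h,p)$, its quadratic form
is $-\jb{S(\phi)M^{-1}h,p}$. Along the flow $e^{\vartheta\Lambda}$ this is the
derivative of the bounded function $-\frac12\jb{S(\phi)M^{-1}h,M^{-1}h}$, so
its mean value is zero. The pair $(w,\mathsf e)$ is treated in the same way.
Hence $\op H(\phi)$ is skew-symmetric.

Part (2) is \eqref{s4}. For $\lambda=a$, both $\cur(\sigma_1,D_a\sigma_1)$ and
$[W^\mu,\op F^\fp_{\mu a}]$ contain a factor $\psi^\flat$. The term $\op Q$ is
the current of $\chi_1$. Its mean value vanishes because $\fh$ commutes with
$\op Y(\Phi_0)$ while $\alpha_a$ anticommutes with it. Part (3) is \eqref{s2};
the monomials $\sigma_0*D\sigma_0$ and $\sigma_0*\op F^\fh$ cannot occur there,
since they are not Lorentz scalars. The equations
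$D_\tau\op B=-\curl\op E+u*u$ and $D_\tau\nabla\phi=\nabla\pi-E\phi$ complete
\eqref{sys}.
\end{proof}

\subsection{Covariant calculus inequalities}

We write $\|\cdot\|_q$ for the $L^q(\HH)$-norm and
$\|f\|_{H^k}=\sum_{l\le k}\|\nabla^lf\|_2$. Let $S_R$ be the sphere of radius
$R$ about the origin of $\HH$, and $\ang$ the part of $\nabla$ tangent to it.
We use the norms
\[
\|f\|_\sh=\sup_{R_0\ge0}\|f\|_{L^2(R_0\le R\le R_0+1)},\qquad
\|f\|_{H^1_\sh}=\|(f,\nabla f)\|_\sh,
\]
and we let $\|f\|_{3,\ul}$ be the supremum of the $L^3$-norms of $f$ on unit
balls.

\begin{lem}\label{lem_calc}
The following hold with constants independent of $A$.
\begin{itemize}
\item[(1)] $\|f\|_6+\|f\coth R\|_2\lesssim\|f\|_{H^1}$, \
$\|f\|_2\le\|\nabla f\|_2$, \ and \
$\|f\|_{L^2(S_R)}\lesssim\|f\|_{H^1_\sh}$.
\item[(2)] $\|f\|_{H^k}\lesssim\|f\|_2^{1-k/N}\|f\|_{H^N}^{k/N}$ for $k\le N$,
and $\|f\|_\infty+\|\nabla f\|_3\lesssim\|f\|_2^{1/4}\|f\|_{H^2}^{3/4}$.
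\item[(3)] $\|fg\|_2\lesssim\|f\|_{3,\ul}\|g\|_{H^1}$ and
$\|fg\|_\sh\lesssim\|f\|_{3,\ul}\|g\|_{H^1_\sh}$. Moreover,
\begin{align*}
\bigl\||\nabla^{l_1}f|\cdots|\nabla^{l_j}f|\bigr\|_2
&\lesssim\|f\|_\infty^{j-1}\|f\|_{H^k}&&(l_1+\dots+l_j\le k),\\
\bigl\||\nabla^{l_1}f||\nabla^{l_2}f|\bigr\|_2
&\lesssim\|f\|_{3,\ul}\|f\|_{H^k}&&(l_1+l_2\le k-1).
\end{align*}
\item[(4)] If $\|B\|_{3,\ul}\le1$, then
$\|f\|_{H^1_\sh}\lesssim\|(f,\dv f,\curl f)\|_\sh$ for vector fields, and
$\|f\|_{H^1}\lesssim\|(f,\alpha^a\nabla_af)\|_2$ for spinors.
\end{itemize}
\end{lem}

\begin{proof}
Kato's inequality $|\nabla|f||\le|\nabla f|$ reduces (1) to the scalar Sobolev,
Hardy, Poincar\'e and trace inequalities on $\HH$. For any metric connection,
integration by parts gives
$\|\nabla f\|_q^2\lesssim\|f\|_{q_1}\|\nabla^2f\|_{q_2}$ when $q\ge2$ and
$2/q=1/q_1+1/q_2$; see \cite[\S12]{Ha}. Iterating this we obtain
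\begin{equation}\label{GN}
\|\nabla^lf\|_q\lesssim\|f\|_{q_1}^{1-l/k}\|\nabla^kf\|_{q_2}^{l/k},\qquad
\frac1q=\frac{1-l/k}{q_1}+\frac{l/k}{q_2},\quad q_1,q_2\ge2 .
\end{equation}
Together with the scalar inequality
$\|f\|_\infty^2\lesssim\|f\|_6\|(f,\nabla f)\|_6$, this proves (2). The first
two bounds in (3) follow from the H\"older and Sobolev inequalities on a cover
by unit balls with bounded overlap. The third follows from \eqref{GN} with
$(q_1,q_2)=(\infty,2)$. For the fourth, cut $f$ off near each ball, use
\eqref{GN} with $(q_1,q_2)=(3,6)$ and $k$ replaced by $l_1+l_2$, and sum the
squares. Finally, the Bochner and Lichnerowicz formulas show that
$\|\nabla f\|_2^2$ differs from $\|(\dv f,\curl f)\|_2^2$, respectively from
$\|\alpha^a\nabla_af\|_2^2$, by at most
$C\int(1+|B|)|f|^2\lesssim\|f\|_2\|f\|_{H^1}$. This gives (4), after a radial
cut-off in the first case.
\end{proof}

We will often apply (2) locally, that is, to $f$ times a cut-off function which
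equals $1$ on a unit ball and is supported in the concentric ball of radius $2$.

\subsection{Energy inequalities}

Let $Z$ be a vector field on $\HH$ with values in $\fh\otimes\C$. We decompose
it orthogonally as
\[
Z=Z_++Z_-+Z_R\,\pa_R,\qquad i\,\pa_R\times Z_\pm=\pm Z_\pm .
\]
The part $Z_+$ is outgoing radiation, and $Z_g=(Z_-,Z_R)$ will be called the
good part. If $\op Z_g=0$, then $E=-\pa_R\times B$, and the contraction of the
curvature with $\pa_\tau+\pa_R$ vanishes. In general this contraction is
therefore $O(|\op Z_g|)$. We set
\begin{align*}
[Z]_\gamma&=\|e^{\gamma R}Z_g\|_2+\|Z\|_\sh,\\
[\phi,\pi]_\gamma&=\|e^{\gamma R}(\pi+\nabla_R\phi+\phi\coth R,\ \ang\phi)\|_2
+\|(\phi,\nabla\phi,\pi)\|_\sh .
\end{align*}
In the next two propositions the connection and the fields are arbitrary smooth
ones on $[\tau_0,T]\times\HH$. The unknowns vanish for large $R$, except that
$Z$ may be $O(e^{-2R})$. Suprema are taken over $[\tau_0,T]$, and the constants
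do not depend on $T$. The proofs are given in the Appendix.

\begin{prp}\label{prp_bos}
Let $0<\gamma\le1/2$.
\begin{itemize}
\item[(1)] If $D_\tau Z+i\curl Z=j$ and $\dv Z=q$, then
\[
\sup\,[Z]_\gamma\lesssim[Z]_\gamma(\tau_0)
+\sup\bigl(\|e^{\gamma R}(j_+,j_-,j_R+q)\|_2+\|j\|_\sh\bigr).
\]
\item[(2)] If $D_\tau\phi=\pi+j$ and $D_\tau\pi=(\Delta+1)\phi+f$, then
\[
\sup\,[\phi,\pi]_\gamma\lesssim[\phi,\pi]_\gamma(\tau_0)
+\sup\bigl(\|e^{\gamma R}(f,j,\nabla j,|\op Z_g||\phi|)\|_2
+\||\op Z||\phi|\|_\sh\bigr).
\]
\end{itemize}
\end{prp}

What matters here is that the sources need only be bounded in $\tau$.

\begin{prp}\label{prp_fer}
Let $\gamma=1/50$ and $\delta>0$. Suppose that
$D_\tau\nu+\alpha^a\nabla_a\nu=\phi*\nu+f_1$, and that
\[
\eta_0:=\sup\bigl(\|\op Z\|_{3,\ul}
+\|e^{3\gamma R}(\op Z_g,\nabla\phi)\|_{3,\ul}
+\|e^{3\gamma R}\phi\|_\infty\bigr)
\]
is small enough, depending on $\delta$. Then
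\[
\|e^{-\gamma R}\nu(\tau)\|_2\lesssim\rho^{\delta-\gamma}
\Bigl(\|e^{2\gamma R}\nu(\tau_0)\|_{H^1}
+\|\rho^\gamma e^{2\gamma R}f_1\|_{L^2([\tau_0,T];H^1)}\Bigr).
\]
\end{prp}

\section{A priori estimate and bootstrap argument}\label{sec_apriori}

In this section we state an a priori estimate and deduce
Theorem~\ref{thm_main} from it. We start with the local theory.

In the temporal gauge, $(\op A_j,\op F,\Phi,\op D\Phi,\chi)$ solves a
semilinear symmetric hyperbolic system with propagation speed $1$. The
relations defining $\op F_{jk}$ and $\op D_j\Phi$ are preserved by this system,
and so is the Gauss law, by the conservation of the Noether current. We use
the standard facts (\cite[Chapter~16]{Ta}) that such a system has unique smooth
local solutions, that they are $O(\eps)$ on a fixed time interval for small
data, and that they extend past a spacelike slice as long as they stay bounded.

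By finite speed of propagation, the solution for $t-r\le1$ is the Coulomb field
\[
\op A_j=-(t-2)Qx_j/r^3,\qquad \Phi=\Phi_0,\qquad\chi=0,\qquad |Q|\lesssim\eps .
\]
In hyperbolic coordinates this means, up to an $H$-valued gauge transformation,
\begin{equation}\label{ext}
(u,\phi,\nu,\op B)=0,\qquad \op E=Qs^{-2}\pa_R\qquad\text{for } e^R\ge\rho .
\end{equation}
All nonlinear terms in Lemma~\ref{lem_sys} vanish in this region. The rest of
the hyperboloid $\rho=2$ lies in $2\le t\le5/2$. Hence
\begin{equation}\label{data}
\|V(\tau_0)\|_{H^N}\lesssim\eps .
\end{equation}

Let $T\ge\tau_0$. Suppose that a smooth solution exists on
$\{t\ge2,\ t^2-r^2\le e^{2T}\}$, and that $\Phi$ stays in a fixed small
neighborhood of $G\Phi_0$ in which Section~\ref{sec_prelim} applies. Define
\begin{align*}
\op X(T)=\sup_{\tau_0\le\tau\le T}\Bigl(&\|e^{5R/2}u\|_\infty+\|v\|_{H^1_\sh}
+[\op Z]_{1/2}+[\phi,\pi]_{1/2}\\
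&+\rho^{1/1000}\|\nu\|_\infty+\rho^{-1/10}\|V\|_\infty\Bigr).
\end{align*}
From now on $\delta>0$ is small, and $\rho^+$ stands for $\rho^{C_0\delta}$ with
an absolute constant $C_0$ which may change from line to line.

\begin{prp}\label{prp_apriori}
Assume {\rm({\bf a})} and {\rm({\bf b})}. For each sufficiently small $\delta$
there are $N$, $C$ and $\eps_1>0$, independent of $T$, such that
$\eps\le\eps_1$ and $\op X(T)\le\eps^{2/3}$ imply
\begin{equation}\label{concl}
\op X(T)\le C\eps,\qquad |v|+|\nu|\le C\eps\rho^+e^{-R}.
\end{equation}
Moreover there is a field $\Psi$, given by a formula independent of $T$, with
\begin{equation}\label{concl2}
|\psi-\Psi|+\bigl|D_\tau\Psi-(\rho\Lambda+\op H(\phi))\Psi\bigr|
\le C\eps\rho^{-1/3}e^{-5R/2}.
\end{equation}
\end{prp}

We postpone the proof to Section~\ref{sec_proof}.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By \eqref{ext} and \eqref{data}, $\op X(\tau_0)\lesssim\eps$. Let $T^*$ be the
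supremum of those $T$ for which the solution exists as above and
$\op X(T)\le\eps^{2/3}$. By continuity $T^*>\tau_0$, and
Proposition~\ref{prp_apriori} gives $\op X(T)\le C\eps$ for $T<T^*$.

Suppose $T^*<\infty$. The set $\{t\ge2,\ t-r\ge1,\ \rho<e^{T^*}\}$ is bounded.
On it the gauge invariant quantities $|\op F|$, $|\Phi|$, $|\op D\Phi|$,
$|\chi|$ are bounded, and $\Phi$ is within $C\eps$ of $G\Phi_0$. In the temporal
gauge $\pa_t\op A_j=\op F_{0j}$, so $\op A$ is bounded too. Thus the solution
extends past $\rho=e^{T^*}$. Since $\op X$ is continuous and
$C\eps<\eps^{2/3}$, this contradicts the definition of $T^*$. Hence
$T^*=\infty$.

The estimates \eqref{dec1}, \eqref{dec2} are clear for $t-r\le1$, and they
follow from the local theory for $\rho\le2$. Elsewhere we have
$t\simeq\rho e^R$ and $\rho^2\simeq t\jb{t-r}$. Passing to Cartesian components
costs a factor $e^R$ for one-forms and two-forms, and $e^{R/2}$ for spinors.
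Thus \eqref{concl} gives \eqref{dec1} and \eqref{dec2}, with $\sigma'$ in place
of $\sigma$ and $C_0\delta$ in place of $\delta$. The quadratic terms in
$\sigma-\sigma'$ obey the same bounds. Since $\delta$ is arbitrarily small, the
proof is complete.
\end{proof}

\begin{cor}\label{cor_scat}
For the solution in Theorem~\ref{thm_main}, there is a solution $\Psi^\infty$ of
\eqref{reduced} such that
$|\psi-\Psi^\infty|\lesssim\eps\rho^{-1/3}e^{-5R/2}$. In particular, the norm
of the component of $\psi$ in each eigenspace of $\Lambda$ converges uniformly
on $\HH$ as $\rho\to\infty$.
\end{cor}

\begin{proof}
The propagator of \eqref{reduced} is an isometry and commutes with $\Lambda$.
Integrate the error in \eqref{concl2} from $\tau$ to $\infty$ by Duhamel's
formula.
\end{proof}

\section{Proof of Proposition~\ref{prp_apriori}}\label{sec_proof}

Throughout this section $\tau\in[\tau_0,T]$ and $\op X(T)\le\eps^{2/3}$. We put
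\[
\eta=\eps+\op X(T),\qquad \theta=6/N,\qquad
\eta_*=\eps^\theta\eta^{1-\theta},
\]
so that $\eps\le\eta_*\le\eta\le2\eps^{2/3}$. We first fix $\delta$, then $N$,
and finally take $\eps$ small. Our goal is
\begin{equation}\label{goal}
\op X(T)\lesssim\eta_*+\eta^2 .
\end{equation}
By Young's inequality this implies $\eta\lesssim\eps$. We obtain slowly growing
bounds in \S\ref{sec_high} and \S\ref{sec_rot}. We then treat the massive
fields, the massless fermions and the massless bosons, in this order. The
definition of $\op X$, together with \eqref{EE} and Lemma~\ref{lem_calc}, gives
\begin{equation}\label{low}
\|(u,\phi,\nu)\|_\infty+\|(V,\op Z)\|_{3,\ul}\lesssim\eta,\qquad
\|\op Z\|_{H^k}\lesssim\|V\|_{H^k}.
\end{equation}

\subsection{$L^2$-estimates of high order}\label{sec_high}

Apply $\nabla^k$, $k\le N$, to \eqref{sys}. The commutators with $D_\tau$ and
$\nabla_a$ consist of $1*\nabla^{k-1}V$, which comes from the curvature of
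$\HH$, and of terms $\nabla^{l_1}\op Z*\nabla^{l_2}V$ with $l_1+l_2=k-1$. Since
$\nabla\phi$ is a component of $v$, the difference
$\nabla^k(\phi*v)-\phi*\nabla^kv$ consists of terms
$\nabla^{l_1}v*\nabla^{l_2}v$ with $l_1+l_2=k-1$. The other explicit products in
\eqref{sys} involve only $u,\phi,\nu$. By \eqref{low} and
Lemma~\ref{lem_calc}\,(3), all these nonlinear terms are
$O(\eta\|V\|_{H^k})$ in $L^2$.

The unscaled fields are linear in $V$ with coefficients $O(\rho^{-1})$, and
$\rho^{-1}\|V\|_\infty\le\eta$. So the chain rule and
Lemma~\ref{lem_calc}\,(3) also give
\begin{equation}\label{Rest}
\|\op R\|_{H^k}\lesssim\rho^{-1/2}\bigl(\|V\|_\infty+\|V\|_\infty^3\bigr)
\|V\|_{H^k}\lesssim\eta\rho^{-1/5}\|V\|_{H^k}.
\end{equation}
The operators $\Lambda$, $\Gamma^a\nabla_a$ and $\alpha^a\nabla_a$ are
skew-symmetric on $L^2$. Hence
\[
\frac{d}{d\tau}\|\nabla^kV\|_2\le|\beta|\,\|\nabla^kV\|_2
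+C_k\|\nabla^{k-1}V\|_2+C_k\eta\|V\|_{H^k},
\]
where the middle term is absent for $k=0$. Multiply by $c_N^k$, with $c_N>0$
small, and sum over $k$. For small $\eta$, Gronwall's lemma and \eqref{data}
yield
\begin{equation}\label{top}
\|V\|_{H^N}\lesssim\eps\rho^\kappa,\qquad \kappa=|\beta|+1 .
\end{equation}
The exponent $\kappa$ does not depend on $N$. We now fix $N$ so large that
$(\kappa+3)\theta\le\delta/2$.

By \eqref{ext} and the definition of $\op X$, we have
$\|(u,v)\|_2\lesssim\eta(1+\tau)^{1/2}$. The Dirac equation conserves
$\|\rho^{3/2}\chi\|_2$, because $\op Y$ is Hermitian, so
$\|\nu\|_2\lesssim\eps$. Interpolating with \eqref{top}, we get
\begin{equation}\label{mid}
\|V\|_{H^6}\lesssim\eta_*\rho^\delta .
\end{equation}
This bounds the last term of $\op X$ as required in \eqref{goal}. Let $\mathbb B_y$ be
the ball of radius $2$ about $y$. For any component $f$ of $V$, the local
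version of the same interpolation reads
\begin{equation}\label{locint}
|\nabla^kf(y)|\lesssim\|f\|_{L^2(\mathbb B_y)}^{1-\theta}(\eps\rho^\kappa)^\theta,
\qquad k\le4 .
\end{equation}
Since $e^R\le\rho$ on the support of $u$, it follows that
\begin{equation}\label{ptu}
|\nabla^ku|\lesssim\eta_*\rho^\delta e^{-5R/2},\qquad k\le4 .
\end{equation}
In particular $\|\op Z\|_{H^1_\sh}\lesssim\eta$, by \eqref{EE}.

\subsection{Pointwise estimates for the massless fields}\label{sec_rot}

In this part we show that
\begin{equation}\label{ptv}
|\nabla^k(v,\nu)|\lesssim\eta_*\rho^+e^{-R},\qquad k\le4 .
\end{equation}
Let $\op L$ denote the three gauge covariant Lie derivatives along the
rotations about the origin of $\HH$. They act as derivations on equivariant
expressions. Their commutators with $D_\tau$ and $\nabla$ are of order zero and
size $O(s|\op Z|)$. Moreover $|\op Lf|\lesssim e^R(|f|+|\nabla f|)$ and
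$|\op L\phi|\lesssim s|\nabla\phi|$, and $|\op Lf|$ controls the gradient of
$|f|$ in $\omega$. Ladyzhenskaya's inequality on $\mathbb S^2$, integrated in
$R$, therefore gives
\begin{equation}\label{lady}
\bigl\|s|f||g|\bigr\|_2^2\lesssim
\sup_R\|f\|_{L^2(S_R)}\,\sup_R\|g\|_{L^2(S_R)}\,
\|(f,\op Lf)\|_2\,\|(g,\op Lg)\|_2 .
\end{equation}
Put
\[
\mathsf y=\|\op Lv\|_2+\rho^{-\delta}\|\op L\nu\|_2+\eta\rho^\delta .
\]
By the trace inequality and \eqref{mid},
$\|v\|_{L^2(S_R)}\lesssim\eta$ and $\|\nu\|_{L^2(S_R)}\lesssim\eta\rho^\delta$.
So \eqref{lady} implies
\begin{equation}\label{lady2}
\bigl\|s|v|^2\bigr\|_2+\rho^{-\delta}\bigl\|s|v||\nu|\bigr\|_2
\lesssim\eta\mathsf y .
\end{equation}

Apply $\op L$ to the second equation of \eqref{sys}, and $\rho^{-\delta}\op L$
to the third. We claim that all commutators and nonlinear terms are
$O(\eta\mathsf y)$ in $L^2$. For the commutators and for $(\op L\phi)*v$, this
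follows from \eqref{lady2} and \eqref{EE}. By \eqref{mid} and \eqref{ptu}, we
have $\|\op Lu\|_2\lesssim\eta\rho^\delta$ and
$\|u*\op L\nu\|_2\lesssim\eta^2\rho^\delta$. For $\nu*\op L\nu$ we use
$\|\nu\|_\infty\le\eta\rho^{-1/1000}$. As in \eqref{Rest},
$|\op L\op R|\lesssim\eta\rho^{-1/5}|\op LV|$. The other terms are covered by
\eqref{low}. This proves the claim.

Now consider
\[
\mathsf E=\|\op L(\op E,\op B,\nabla\phi,\pi)\|_2^2
-(1-\delta^2)\|\op L\phi\|_2^2
+\rho^{-2\delta}\|\op L\nu\|_2^2+\eta^2\rho^{2\delta}.
\]
By Lemma~\ref{lem_calc}\,(1) and \eqref{lady2},
$\|\op L\phi\|_2\le\|\nabla\op L\phi\|_2\le\|\op L\nabla\phi\|_2+C\eta\mathsf y$.
For $\eta\ll\delta^2$ it follows that $\mathsf E\gtrsim\delta^2\mathsf y^2$ and
$2\mathsf E\ge\|\op L\pi\|_2^2+\delta^2\|\op L\phi\|_2^2+\eta^2\rho^{2\delta}$.
The linear part of the equation for $v$ consists of the Maxwell equations and
\[
D_\tau\phi=\pi,\qquad D_\tau\nabla\phi=\nabla\pi,\qquad
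D_\tau\pi=\dv\nabla\phi+\phi .
\]
Therefore
\[
\mathsf E'\le2\delta^2\|\op L\phi\|_2\|\op L\pi\|_2
+2\delta\eta^2\rho^{2\delta}+C\eta\mathsf y^2\le8\delta\mathsf E,
\]
and so $\|\op L(v,\nu)\|_2\lesssim\eta\rho^+$.

If $y$ is at distance $R\ge3$ from the origin, then $\mathbb B_y$ subtends a solid
angle $O(e^{-2R})$. The embedding
$H^1(\mathbb S^2)\subset L^{2/\delta}(\mathbb S^2)$ and H\"older's inequality
give
\begin{equation}\label{ball}
\|(v,\nu)\|_{L^2(\mathbb B_y)}\lesssim\eta\rho^+e^{-(1-\delta)R},
\end{equation}
and for $R\le3$ this follows from \eqref{mid}. Now \eqref{ptv} follows from
\eqref{locint} when $e^R\le\rho$, and from \eqref{ext} otherwise.

\subsection{Pointwise estimates for the massive fields}\label{sec_ode}

We write $f\in\op K(a,b)$ if $f$ vanishes for $e^R\ge\rho$ and
\[
|\nabla^kf|\lesssim\eta_*\rho^{-a}e^{-bR},\qquad k\le2,
\]
and we abbreviate $\op K=\op K(1/3,5/2)$. By \eqref{ptu} and \eqref{ptv},
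$\op R\in\op K(1/3,2)$. On the region $e^R\le\rho$ we have
\begin{equation}\label{trade}
\rho^{-1}e^{-2R}\le\rho^{-1/2}e^{-5R/2}.
\end{equation}
Thus $\rho^{-1/2}\op R\in\op K$, and \eqref{flat} gives
\begin{equation}\label{ptflat}
|\nabla^k\psi^\flat|\lesssim\eta_*\rho^{-1/2}\rho^+e^{-5R/2},\qquad k\le3 .
\end{equation}

After complexification we write $\psi=\sum_m\psi_m$, where
$\Lambda\psi_m=im\psi_m$ and $m\ne0$. We say that $\psi_m$ and $\nabla\psi_m$
have frequency $m$, and that $v$ and $\nu$ have frequency $0$. The frequency
of a product is the sum of the frequencies of its factors.\begin{lem}\label{lem_nf}
Let $f$ be a parallel linear expression in $(\psi_{m'},\nabla\psi_{m'})$, or a
parallel product of two or three of the fields $\psi_{m''},v,\nu$ with total
frequency $m'$. It may be multiplied by $\rho^{-1/2}$, and it is assumed to
vanish for $e^R\ge\rho$. If $m\ne m'$, then $k=f/(i(m'-m)\rho)$ satisfies
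\[
k\in\op K,\qquad f-(D_\tau-im\rho)k\in\op K .
\]
\end{lem}

\begin{proof}
Put $\dot f=(D_\tau-im'\rho)f$. Then
\[
(D_\tau-im\rho)k=f+\frac{\dot f-f}{i(m'-m)\rho}.
\]
By \eqref{sys}, \eqref{ptu} and \eqref{ptv}, we have for $l\le3$
\[
|\nabla^l(D_\tau-\rho\Lambda)\psi|\lesssim\eta_*\rho^+e^{-2R},\qquad
|\nabla^lD_\tau(v,\nu)|\lesssim\eta_*\rho^+e^{-R}.
\]
Using also $D_\tau\nabla\psi=\nabla D_\tau\psi-E\psi$, we get
$|\nabla^l(f,\dot f)|\lesssim\eta_*\rho^+e^{-2R}$ for $l\le2$. The lemma follows
from \eqref{trade}.
\end{proof}

Project \eqref{psi} onto the eigenspace of $\Lambda$ with eigenvalue $im$. The
terms containing $\psi^\flat$, the term $\rho^{-1/2}\op R$, and the terms of
$\rho^{-1/2}\op P$ containing $u$ all belong to $\op K$. The other terms of
$\rho^{-1/2}\op P$, as well as $\phi*\nu$, have frequency $0$. The term $\ell$
has frequency $-m$. The part of $\Xi(\phi)\psi$ with frequency $m$ is
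$\op H(\phi)\psi_m$. So Lemma~\ref{lem_nf} removes everything except this last
part. Subtracting the corresponding fields $k$ from $\psi$, we obtain a real
field $\Psi$ with
\begin{equation}\label{ODE}
\psi-\Psi\in\op K,\qquad
D_\tau\Psi-(\rho\Lambda+\op H(\phi))\Psi\in\op K(1/3-C_0\delta,5/2).
\end{equation}
The loss $C_0\delta$ comes only from derivatives of $\phi$ in
$\op H(\phi)(\psi-\Psi)$. By \eqref{low}, it is absent in the undifferentiated
bound, which is the only one we use.

Here the Hermitian structure enters. The connection $D_\tau$ is metric and
$\rho\Lambda+\op H(\phi)$ is skew-symmetric. Hence
\[
\pa_\tau|\Psi|^2\lesssim\eta_*\rho^{-1/3}e^{-5R/2}|\Psi| .
\]
Integrating this, and using \eqref{ptflat} and \eqref{ODE}, we conclude that
\begin{equation}\label{goal1}
\|e^{5R/2}(\Psi,u)\|_\infty\lesssim\eta_* .
\end{equation}

\subsection{Decay of the massless fermions}\label{sec_nu}

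We first derive a spatial decay which is uniform in $\tau$:
\begin{equation}\label{gain}
\|e^{R/16}(\op Z_g,\nabla\phi)\|_{3,\ul}+\|e^{R/16}\phi\|_\infty\lesssim\eta .
\end{equation}
It suffices to consider balls $\mathbb B_y$ with $R\ge3$. For the curvature,
\[
\|\op Z_g\|_{L^3(\mathbb B_y)}\le\|\op Z_g\|_{L^2(\mathbb B_y)}^{1/2}
\|\op Z\|_{L^6(\mathbb B_y)}^{1/2}\lesssim\eta e^{-R/4}.
\]
On the sphere $S_R$, the Gagliardo--Nirenberg and Kato inequalities give
\begin{equation}\label{GN2}
\|\phi\|_{L^{2k}(S_R)}^k\lesssim\|\phi\|_{L^2(S_R)}
\|(\ang\phi,s^{-1}\phi)\|_{L^2(S_R)}^{k-1},\qquad k=2,3 .
\end{equation}
Each sphere meets $\mathbb B_y$ in a set of bounded area. So H\"older's inequality and
\eqref{GN2} with $k=2$ give $\|\phi\|_{L^2(\mathbb B_y)}^2\lesssim\eta^2e^{-R/2}$. Since
$\|\phi\|_{H^2(\mathbb B_y)}\lesssim\eta$, the bounds for $\phi$ in \eqref{gain} follow
from Lemma~\ref{lem_calc}\,(2).

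In the last equation of \eqref{sys}, each term of $\phi*\psi$ has non-zero
frequency. By Lemma~\ref{lem_nf} with $m=0$, there is $k\in\op K$ such that
$\nu_1=\nu-k$ solves
\[
D_\tau\nu_1+\alpha^a\nabla_a\nu_1=\phi*\nu_1+f_1,\qquad
|f_1|+|\nabla f_1|\lesssim\eta_*\rho^{-1/4}e^{-2R}.
\]
As $3/50<1/16$, \eqref{gain} allows us to apply Proposition~\ref{prp_fer}. It
gives
\[
\|\nu\|_{L^2(\mathbb B_y)}\lesssim\eta\rho^{\delta-1/50}e^{R/50}.
\]
Multiply the power $1/10$ of this bound by the power $9/10$ of \eqref{ball},
and use \eqref{locint} and $e^R\le\rho$. For small $\delta$ we obtain
\begin{equation}\label{goal2}
|\nabla^k\nu|\lesssim\eta_*\rho^{-1/500}\rho^+e^{-7R/8}
\lesssim\eta_*\rho^{-1/1000}e^{-7R/8},\qquad k\le4 .
\end{equation}

\subsection{Uniform estimates for the massless bosons}\label{sec_unif}

It remains to prove
\begin{equation}\label{goal3}
\|v\|_{H^1_\sh}+[\op Z]_{1/2}+[\phi,\pi]_{1/2}\lesssim\eta_*+\eta^2 .
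\end{equation}
By \eqref{ptu}, \eqref{ptflat} and \eqref{goal2}, the terms $\op R$,
$u*\psi^\flat$ and $(u,\nu)*\nu$ belong to $\op K'=\op K(0,7/4)$. We will use
\begin{equation}\label{sum}
e^{R/2}e^{-7R/4}\in L^2(\HH),\qquad
\|e^{R/32}f\|_2\lesssim\|e^{R/16}f\|_\sh .
\end{equation}
In each application of Proposition~\ref{prp_bos} below, the initial term is
$O(\eta_*)$ by \eqref{ext} and \eqref{data}.

\medskip
\noindent\underline{{\bf (i)} The gauge field.}\
The quadratic form $\op Q$ has no part of frequency zero. By
Lemma~\ref{lem_nf}, there is $k\in\op K$ with $\op Q(\psi)-D_\tau k\in\op K$.
Put $Z=\op E-k+iB$, so that $Z-\op Z\in\op K$. From \eqref{bianchi},
\eqref{EE}, \eqref{max} and \eqref{goal1} we get
\begin{equation}\label{Zeq}
D_\tau Z+i\curl Z=\cur(\phi,\nabla\phi)+j_1,\qquad
\dv Z=\cur(\phi,\pi)+q_1,
\end{equation}
where $|j_1|+|\nabla j_1|+|q_1|\lesssim\eta_*e^{-7R/4}$. We have no uniform bound
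for $\nabla q_1$. Since $\cur(\phi,\phi)=0$,
\[
\cur(\phi,\nabla_R\phi)+\cur(\phi,\pi)
=\cur(\phi,\pi+\nabla_R\phi+\phi\coth R).
\]
The tangential part of the current is $\cur(\phi,\ang\phi)$. Hence
Proposition~\ref{prp_bos}\,(1) gives
\begin{equation}\label{Z0}
[Z]_{1/2}\lesssim\eta_*+\sup\|\phi\|_\infty[\phi,\pi]_{1/2}
\lesssim\eta_*+\eta^2 .
\end{equation}

Next let $Z'=\curl Z$, and write $(E\times Z)_a=\epsilon_{abc}[E_b,Z_c]$ and
$B\cdot Z=[B_a,Z_a]$. Then
\begin{align*}
D_\tau Z'+i\curl Z'&=j':=\curl\bigl(\cur(\phi,\nabla\phi)+j_1\bigr)-E\times Z,\\
\dv Z'&=q':=B\cdot Z .
\end{align*}
The charge density has disappeared. The new quadratic terms have a null
structure. Indeed, take a positive frame with third vector $\pa_R$, and suppose
for a moment that $Z=\op Z=\op Z_+$. Then $E_3=B_3=0$ and
$(B_1,B_2)=(-E_2,E_1)$, whence
\[
E\times Z=2[E_1,E_2]\,\pa_R,\qquad B\cdot Z=2[E_1,E_2].
\]
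These terms contribute nothing to $j'_\pm$ or to $j'_R+q'$. By bilinearity, in
general
\[
|j'_+|+|j'_-|+|j'_R+q'|\lesssim|\op Z_g||\op Z|+|\nabla\phi|^2
+|\phi||\nabla^2\phi|+\eta_*e^{-7R/4}(1+|\op Z|).
\]
By \eqref{gain}, \eqref{sum} and Lemma~\ref{lem_calc}\,(3), the right-hand side
multiplied by $e^{R/32}$ is $O(\eta_*+\eta^2)$ in $L^2$. Also
$\|j'\|_\sh\lesssim\eta_*+\eta^2$. Proposition~\ref{prp_bos}\,(1) with
$\gamma=1/32$ now gives $\|\curl Z\|_\sh\lesssim\eta_*+\eta^2$. The same bound
for $\|\dv Z\|_\sh$ is immediate from \eqref{Zeq}. By \eqref{Z0} and
Lemma~\ref{lem_calc}\,(4),
\[
\|(\op E,\op B)\|_{H^1_\sh}+[\op Z]_{1/2}\lesssim\eta_*+\eta^2 .
\]

\medskip
\noindent\underline{{\bf (ii)} The scalar field.}\
In \eqref{wave}, apply Lemma~\ref{lem_nf} to the terms of $\psi*\psi$ with
non-zero frequency, and replace $\psi$ by $\Psi$ in the others. We obtain
$k\in\op K$ and $j\in\op K'$ such that $\phi_1=\pi-k$ satisfies
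\begin{equation}\label{phi0}
D_\tau\phi=\phi_1+k,\qquad D_\tau\phi_1=(\Delta+1)\phi+f+j,
\end{equation}
where
\[
f=\phi*\phi*\phi+f_{\rm res},\qquad f_{\rm res}=\sum_m\Psi_m*\Psi_{-m}.
\]
The terms $\pm im\rho$ cancel in $D_\tau f_{\rm res}$. So \eqref{ODE} and
\eqref{goal1} give
\begin{equation}\label{fres}
|f_{\rm res}|+|D_\tau f_{\rm res}|\lesssim\eta^2e^{-5R}.
\end{equation}
By \eqref{GN2} with $k=3$ and the trace inequality,
\[
\bigl\|e^{R/2}|\phi|^3\bigr\|_{L^2(R\ge1)}\lesssim
\eta^2\bigl\|e^{R/2}(\ang\phi,s^{-1}\phi)\bigr\|_{L^2(R\ge1)}\lesssim\eta^3,
\]
and the region $R\le1$ is covered by \eqref{low}. Furthermore
\[
\bigl\|e^{R/2}|\op Z_g||\phi|\bigr\|_2+\bigl\||\op Z||\phi|\bigr\|_\sh
\le\|\phi\|_\infty[\op Z]_{1/2}\lesssim\eta^2 .
\]
Proposition~\ref{prp_bos}\,(2) applied to \eqref{phi0} yields
$[\phi,\pi]_{1/2}\lesssim\eta_*+\eta^2$.

Next put $\pi_1=(\Delta+1)\phi+f$. Then $D_\tau\phi_1=\pi_1+j$ and
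$D_\tau\pi_1=(\Delta+1)\phi_1+f'$, where
\[
f'=(\Delta+1)k-2E^a\nabla_a\phi-(\dv E)\phi+D_\tau f .
\]
Note that neither $k$ nor $j$ is differentiated in $\tau$. By \eqref{fres},
\[
|f'|+|\op Z_g||\phi_1|\lesssim(\eta_*+\eta^2)e^{-5R/2}
+|\nabla\phi||E|+|\phi|\bigl(|\nabla E|+|\pi|\bigr)+|\op Z_g||\phi_1| .
\]
We have $\|(E,\phi_1)\|_{H^1_\sh}\lesssim\eta$. So \eqref{gain}, \eqref{sum} and
Lemma~\ref{lem_calc}\,(3) show that this expression, multiplied by $e^{R/32}$,
is $O(\eta_*+\eta^2)$ in $L^2$. Also
$\||\op Z||\phi_1|\|_\sh\lesssim\eta^2$. Proposition~\ref{prp_bos}\,(2) with
$\gamma=1/32$ gives $\|(\nabla\phi_1,\pi_1)\|_\sh\lesssim\eta_*+\eta^2$, and
hence the same bound for $\|(\nabla\pi,\Delta\phi)\|_\sh$. Finally,
$|\curl\nabla\phi|\lesssim|B||\phi|$. Lemma~\ref{lem_calc}\,(4), applied to
$\nabla\phi$, gives $\|\nabla^2\phi\|_\sh\lesssim\eta_*+\eta^2$. This proves
\eqref{goal3}.

\medskip
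The estimates \eqref{mid}, \eqref{goal1}, \eqref{goal2} and \eqref{goal3}
together are \eqref{goal}. Therefore $\eta\lesssim\eps$, and \eqref{concl},
\eqref{concl2} follow from \eqref{ptv} and \eqref{ODE}.\qed

\appendix
\section{Appendix}

Here we prove the two energy inequalities. We write $L=D_\tau+\nabla_R$ and
$\Lb=D_\tau-\nabla_R$.

\subsection{Proof of Proposition~\ref{prp_bos}}

We reduce both parts to identities for non-negative functions $n_+,n_-,n_0$ of
$(\tau,R)$. With $n=n_++n_-+n_0$, they read
\begin{align}
\pa_\tau(2n_-+n_0)+\pa_R(n_0-2n_-)+2n_0\coth R&=\mathsf S_1,\label{A1}\\
\pa_\tau n+\pa_R(n_+-n_-)&=\mathsf S_2 .\label{A2}
\end{align}
At $R=0$ we will have $n_0=0$ and $n_+=n_-$. The sources will satisfy
\[
|\mathsf S_1|\lesssim g\,(n_-+n_0)^{1/2},\qquad
|\mathsf S_2|\lesssim g\,n^{1/2}+g_1(n_-+n_0)^{1/2}
\]
with certain functions $g,g_1$ of $(\tau,R)$.

\medskip
\noindent\underline{{\bf (i)} The identities for Maxwell's equations.}\
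Put $P_a=\jb{ie_a\times Z,Z}$ and $T_{ab}=|Z|^2\delta_{ab}-2\jb{Z_a,Z_b}$. The
equations give
\[
\pa_\tau|Z|^2+\dv P=2\jb{Z,j},\qquad
\pa_\tau P_a+\nabla^bT_{ab}=2\jb{ie_a\times Z,j}-2\jb{Z_a,q}.
\]
No derivatives are commuted here, so the curvature does not appear. We have
$P_R=|Z_+|^2-|Z_-|^2$ and $T_{RR}=|Z_+|^2+|Z_-|^2-|Z_R|^2$, and the contraction
of $T$ with $\nabla\pa_R$ is $2|Z_R|^2\coth R$. Let $n_\pm$ and $n_0$ be the
integrals of $|Z_\pm|^2$ and $|Z_R|^2$ over $S_R$. Integrating the first
identity over $S_R$ gives \eqref{A2}. Subtracting the radial component of the
second one gives \eqref{A1}, with
\[
\mathsf S_1=\int_{S_R}\bigl(4\jb{Z_-,j_-}+2\jb{Z_R,j_R+q}\bigr).
\]
We can take $g=\|(j_+,j_-,j_R+q)\|_{L^2(S_R)}$ and $g_1=\|j\|_{L^2(S_R)}$.

\medskip
\noindent\underline{{\bf (ii)} The identities for the wave equation.}\
Put $z=s\phi$, $z_\pm=s\pi\mp\nabla_Rz$ and $z_0=\ang z$. Let
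$\dv^{\rm tan}$ be the covariant divergence on $S_R$. Since
$s(\Delta+1)\phi=\nabla_R^2z+\dv^{\rm tan}z_0$, we find
\begin{align*}
\Lb z_-&=\dv^{\rm tan}z_0+sf+\nabla_R(sj)-E_Rz,\\
Lz_+&=\dv^{\rm tan}z_0+sf-\nabla_R(sj)+E_Rz,\\
(L+\coth R)z_0&=\ang z_-+s\ang j+\op Z_g*z,\\
(\Lb-\coth R)z_0&=\ang z_++s\ang j+\op Z*z .
\end{align*}
Let $n_\pm=\frac12\int|z_\pm|^2d\omega$ and $n_0=\int|z_0|^2d\omega$. The first
and third equations give \eqref{A1}, and all four give \eqref{A2}. At $R=0$ we
have $z_0=0$ and $z_\pm=\mp\phi$. We can take
\[
g=\|(f,\nabla j,j\coth R,|\op Z_g||\phi|)\|_{L^2(S_R)},\qquad
g_1=\||\op Z||\phi|\|_{L^2(S_R)} .
\]

\medskip
\noindent\underline{{\bf (iii)} The estimates.}\
Set $I^2=\int_0^\infty e^{2\gamma R}(2n_-+n_0)\,dR$ and
\[
\mathsf G=I(\tau_0)+\sup_\tau\Bigl(\|e^{\gamma R}g\|_{L^2(0,\infty)}
+\sup_{R_0}\|g_1\|_{L^2(R_0,R_0+1)}\Bigr).
\]
Multiply \eqref{A1} by $e^{2\gamma R}$ and integrate in $R$. The boundary term
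at $R=0$ has the favorable sign, and $2\coth R-2\gamma\ge2\gamma$. Hence
$(I^2)'+2\gamma I^2\lesssim\mathsf GI$, and so $I\lesssim\mathsf G$.

Next take $\varkappa\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For
$\tau_1\in\R$, put
\[
\mathsf H^2=\int_0^\infty\varkappa^2(\tau-R-\tau_1)\,n\,dR .
\]
This vanishes for $\tau\le\tau_1-2$. At later times $R\ge\tau-\tau_1-2$ on the
support of the integrand, and \eqref{A2} gives
\[
(\mathsf H^2)'=\int_0^\infty\bigl((\varkappa^2)'(2n_-+n_0)
+\varkappa^2\mathsf S_2\bigr)dR
\lesssim e^{-\gamma(\tau-\tau_1)}\mathsf G(\mathsf G+\mathsf H).
\]
The exponential is integrable over $\tau\ge\tau_1-2$. Therefore
$\mathsf H\lesssim\mathsf H(\tau_0)+\mathsf G$ uniformly in $\tau_1$. This
proves (1).

For (2), apply the same cut-off to
$(\pa_\tau+\pa_R)|z|^2=2\jb{z,z_-+sj}$. This bounds $\|\phi\|_\sh$. Finally,
$\pi$ and $\nabla_R\phi$ are recovered from $z_\pm$ and $z$, using the
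one-dimensional Hardy inequality for $|z|$ near $R=0$.\qed

\subsection{Proof of Proposition~\ref{prp_fer}}

Write $f=\phi*\nu+f_1$, and split $\nu=\nu_++\nu_-$ with
$\alpha_R\nu_\pm=\pm\nu_\pm$. Let $\nabla^S$ be the connection on the unit
sphere induced by $A$ and the spin connection. In this subsection the index $b$
is tangential. In polar coordinates,
\begin{equation}\label{polar}
\nabla_b=s^{-1}\nabla^S_b+\tfrac12\coth R\,\alpha_b\alpha_R,\qquad
\alpha^a\nabla_a=\alpha_R(\nabla_R+\coth R)+s^{-1}K,
\end{equation}
where $K=\alpha^b\nabla^S_b$. The operator $K$ is skew-symmetric on
$L^2(d\omega)$ and anticommutes with $\alpha_R$. So $z_\pm=s\nu_\pm$ satisfy
\begin{equation}\label{zpm}
Lz_+=-s^{-1}Kz_-+sf_+,\qquad \Lb z_-=-s^{-1}Kz_++sf_- .
\end{equation}
Let $P_b=\sqrt2\,(\nabla^S_b-\frac12\alpha_bK)$. Then $P^*P=-2\Delta^S+K^2$.
The Lichnerowicz formula $K^2=\Delta^S-\frac12+s^2B_R*$ gives
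\begin{equation}\label{twist}
P^*P=-(K^2+1)+s^2B_R*\,.
\end{equation}
We use the weights $w_1=e^{2\gamma(\tau-R)}$ and
$w_2=e^{2\gamma\tau+4\gamma R}$. With $\nu'=\alpha^a\nabla_a\nu$, set
\[
\mathsf y^2=\int_{\HH}w_1\bigl(|\nu|^2+|\nu'|^2\bigr),\qquad
\mathsf S=\|w_2^{1/2}f_1\|_{H^1}.
\]
By Lemma~\ref{lem_calc}\,(4), $\|w_1^{1/2}\nu\|_{H^1}\lesssim\mathsf y$. Put
$g=|\nabla f|+|f|\coth R+|\op Z_g||\nu|$. Since
$w_2^{1/2}=e^{3\gamma R}w_1^{1/2}$, the hypothesis and
Lemma~\ref{lem_calc}\,(1),\,(3) give
\begin{equation}\label{Gest}
\mathsf G:=\|w_2^{1/2}g\|_2\lesssim\eta_0\mathsf y+\mathsf S .
\end{equation}
Below, $\iint$ denotes integration with respect to $dR\,d\omega$.

\medskip
\noindent\underline{{\bf (i)} The incoming component.}\
Define
\[
\xi=(2\nabla_R+\coth R)z_--s^{-1}Kz_+,\qquad \zeta=s^{-1}Pz_- .
\]
By \eqref{zpm},
\begin{equation}\label{Lz}
(L+\coth R)z_-=\xi+sf_- .
\end{equation}
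The commutators $s^{-1}[L,K]$, $s^{-1}[L,P]$ and $[D_\tau,\nabla_R]$ are
$O(|\op Z_g|)$. Apply $\Lb$ to $\xi$, writing $\Lb=L-2\nabla_R$ on its last
term. The terms with $\nabla_R(s^{-1}Kz_+)$ cancel, and so do those with
$s^{-1}\coth R\,Kz_+$. What remains is
\[
\Lb\xi=s^{-2}(K^2+1)z_-+(2\nabla_R+\coth R)(sf_-)-Kf_++O(s|\op Z_g||\nu|).
\]
Together with \eqref{twist} and \eqref{Lz}, this gives
\[
\Lb\xi=-s^{-1}P^*\zeta+O(sg),\qquad (L+2\coth R)\zeta=s^{-1}P\xi+O(sg).
\]
By \eqref{polar},
$\nabla^S_b\nu_-=s(\nabla_b\nu)_--\frac12\cosh R\,\alpha_b\nu_+$. The last term
cancels in $P\nu_-$, so $\zeta=O(s)$ at the origin.

Let $I^2=\iint w_2(|\xi|^2+|\zeta|^2)$. The terms with $P$ and $P^*$ cancel in
$(I^2)'$, and the boundary term from $\xi$ at $R=0$ has the favorable sign.
Therefore
\[
(I^2)'+\iint w_2\bigl(2\gamma|\xi|^2+(4\coth R-6\gamma)|\zeta|^2\bigr)
\lesssim I\mathsf G .
\]
For $J^2=\iint w_2\coth R\,|z_-|^2$, \eqref{Lz} and Young's inequality give
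\[
(J^2)'+\frac12\iint w_2\coth^2R\,|z_-|^2\le2I^2+2\mathsf G^2 .
\]
Put $\mathsf E_1=I^2+\frac\gamma4J^2$ and
$\mathsf D^2=I^2+\iint w_2\coth^2R\,|z_-|^2$. Combining the last two
inequalities with \eqref{Gest}, we get, for some $c>0$,
\begin{equation}\label{E1}
\mathsf E_1'+c\,\mathsf D^2\lesssim\eta_0^2\mathsf y^2+\mathsf S^2 .
\end{equation}

\medskip
\noindent\underline{{\bf (ii)} The full energy.}\
We have
$D_\tau\nu'+\alpha^a\nabla_a\nu'=\alpha^a\nabla_af-\alpha^aE_a\nu$. The charge
identities for $\nu$ and $\nu'$, with the weight $w_1$, give
\begin{equation}\label{yeq}
(\mathsf y^2)'\le4\gamma\int_{\HH}w_1\bigl(|\nu_-|^2+|\nu'_-|^2\bigr)
+C\mathsf y(\eta_0\mathsf y+\mathsf S).
\end{equation}
The integral of $w_1|\nu_-|^2$ is at most $\mathsf D^2$. To treat $\nu'_-$, put
$X_1=\nabla_Rz_-$ and $X_2=s^{-1}Kz_+$. Then $s\nu'_-=X_2-X_1$ and
$2X_1-X_2=\xi-z_-\coth R$. Hence
\[
s^2|\nu'_-|^2\le|\xi-z_-\coth R|^2+2\jb{X_1,X_2}.
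\]
Integrate the last term by parts in $\omega$ and then in $R$. The boundary term
vanishes, and $[\nabla_R,K]=O(s|B|)$. We obtain
\[
\iint w_1\jb{X_1,X_2}=\iint\jb{s^{-1}Kz_-,\,s\nabla_R(w_1\nu_+)}
+O(\eta_0\mathsf y^2).
\]
By \eqref{twist},
$\iint w_1|s^{-1}Kz_-|^2\lesssim\mathsf D^2+\eta_0\mathsf y^2$. Inserting these
bounds in \eqref{yeq}, we find for small $\eta_0$
\begin{equation}\label{E2}
(\mathsf y^2)'\le C\bigl(\mathsf D^2+\mathsf D\mathsf y+\eta_0^{1/2}\mathsf y^2
+\mathsf S\mathsf y\bigr)
\le\delta\mathsf y^2+C_\delta(\mathsf D^2+\mathsf S^2).
\end{equation}

Finally, let $\mathsf E_2=\mathsf y^2+c^{-1}C_\delta\mathsf E_1$. By \eqref{E1}
and \eqref{E2}, $\mathsf E_2'\le2\delta\mathsf E_2+C\mathsf S^2$ if $\eta_0$ is
small enough. Hardy's inequality gives
$\mathsf E_2(\tau_0)\lesssim\|e^{2\gamma R}\nu(\tau_0)\|_{H^1}^2$. Since
$\rho^\gamma\|e^{-\gamma R}\nu\|_2\le\mathsf y$, Gronwall's lemma completes the
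proof.\qed

\begin{thebibliography}{99}\small

\bibitem{Bo} V.~Borges, {\em Modified scattering and asymptotic completeness
for a massive Dirac-wave system in dimension three}, arXiv:2611.18854.

\bibitem{CC} Y.~Choquet-Bruhat and D.~Christodoulou, {\em Existence of global
solutions of the Yang--Mills, Higgs and spinor field equations in $3+1$
dimensions}, Ann. Sci. \'Ecole Norm. Sup. {\bf 14} (1981).

\bibitem{DR} M.~Dafermos and I.~Rodnianski, {\em A new physical-space approach
to decay for the wave equation with applications to black hole spacetimes},
XVIth International Congress on Mathematical Physics, World Scientific, 2010.

\bibitem{DFX} J.-M.~Delort, D.~Fang and R.~Xue, {\em Global existence of small
solutions for quadratic quasilinear Klein--Gordon systems in two space
dimensions}, J. Funct. Anal. {\bf 211} (2004).

\bibitem{DLW} S.~Dong, P.~G.~LeFloch and Z.~Wyatt, {\em Global evolution of the
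$U(1)$ Higgs boson: nonlinear stability and uniform energy bounds},
arXiv:1902.02685.

\bibitem{EM} D.~M.~Eardley and V.~Moncrief, {\em The global existence of
Yang--Mills--Higgs fields in $4$-dimensional Minkowski space, I, II}, Comm.
Math. Phys. {\bf 83} (1982).

\bibitem{FWY} A.~Fang, Q.~Wang and S.~Yang, {\em Global solution for massive
Maxwell--Klein--Gordon equations with large Maxwell field}, arXiv:1902.08927.

\bibitem{FST} M.~Flato, J.~C.~H.~Simon and E.~Taflin, {\em Asymptotic
completeness, global existence and the infrared problem for the Maxwell--Dirac
equations}, Mem. Amer. Math. Soc. {\bf 127} (1997).

\bibitem{Ha} R.~S.~Hamilton, {\em Three-manifolds with positive Ricci
curvature}, J. Differential Geom. {\bf 17} (1982).

\bibitem{HIS} S.~Herr, M.~Ifrim and M.~Spitz, {\em Modified scattering for the
three dimensional Maxwell--Dirac system}, Ann. PDE {\bf 12} (2026), article 14.

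\bibitem{IP} A.~D.~Ionescu and B.~Pausader, {\em On the global regularity for a
wave--Klein--Gordon coupled system}, Acta Math. Sin. {\bf 35} (2019).

\bibitem{Jo} F.~John, {\em Blow-up of solutions of nonlinear wave equations in
three space dimensions}, Manuscripta Math. {\bf 28} (1979).

\bibitem{Ka} S.~Katayama, {\em Global existence for coupled systems of
nonlinear wave and Klein--Gordon equations in three space dimensions}, Math. Z.
{\bf 270} (2012).

\bibitem{Kl} S.~Klainerman, {\em Global existence of small amplitude solutions
to nonlinear Klein--Gordon equations in four space-time dimensions}, Comm. Pure
Appl. Math. {\bf 38} (1985).

\bibitem{KWY} S.~Klainerman, Q.~Wang and S.~Yang, {\em Global solution for
massive Maxwell--Klein--Gordon equations}, arXiv:1801.10380.

\bibitem{LM} P.~G.~LeFloch and Y.~Ma, {\em The global nonlinear stability of
Minkowski space for self-gravitating massive fields. The wave--Klein--Gordon
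model}, Comm. Math. Phys. {\bf 346} (2016).

\bibitem{MZ} S.~Ma and L.~Zhang, {\em Sharp decay estimates for massless Dirac
fields on a Schwarzschild background}, J. Funct. Anal. {\bf 282} (2022).

\bibitem{Ps} M.~Psarelli, {\em Asymptotic behavior of the solutions of
Maxwell--Klein--Gordon field equations in $4$-dimensional Minkowski space},
Comm. Partial Differential Equations {\bf 24} (1999).

\bibitem{SS} D.~Sakoda and H.~Sunagawa, {\em Small data global existence for a
class of quadratic derivative nonlinear Schr\"odinger systems in two space
dimensions}, arXiv preprint, April 2018.

\bibitem{Sh} J.~Shatah, {\em Normal forms and quadratic nonlinear Klein--Gordon
equations}, Comm. Pure Appl. Math. {\bf 38} (1985).

\bibitem{Ta} M.~E.~Taylor, {\em Partial Differential Equations III. Nonlinear
Equations}, 2nd ed., Springer, 2011.

\bibitem{Te} S.~A.~Teukolsky, {\em Perturbations of a rotating black hole. I},
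Astrophys. J. {\bf 185} (1973).

\bibitem{Ts1} Y.~Tsutsumi, {\em Stability of constant equilibrium for the
Maxwell--Higgs equations}, Funkcial. Ekvac. {\bf 46} (2003).

\bibitem{Ts2} Y.~Tsutsumi, {\em Global solutions for the Dirac--Proca equations
with small initial data in $3+1$ space time dimensions}, J. Math. Anal. Appl.
{\bf 278} (2003).

\bibitem{WYY} D.~Wei, S.~Yang and P.~Yu, {\em On the global dynamics of
Yang--Mills--Higgs equations}, arXiv:2203.12143.

\end{thebibliography}
\end{document}
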